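\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
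\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\re}{Re}

\title{The Integrability Theorem for Contact $G$-Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C10 (Primary), 53D10, 58H05, 35N10}

\begin{document}

\begin{abstract}
By a theorem of Goldschmidt--Spencer and Molino, a smooth $G$-structure that is formally flat at every point is flat. We prove the counterpart of this theorem in contact geometry, where the Heisenberg group takes the place of $\R^N$. It holds for every structure group and for structures of every order, with no assumption of analyticity, ellipticity or finite type. The proof rests on a criterion that reduces the non-linear integrability problem to a linear one, and that also gives a short new proof of the classical theorem. We show that the result fails for general bracket-generating distributions, and for general transitive structures on contact manifolds.
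\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first question to ask about a $G$-structure is whether it is \emph{flat}, that is, locally isomorphic to the constant $G$-structure on $\R^N$. Comparing Taylor expansions gives a sequence of obstructions \cite{Guillemin}, and the structure is \emph{formally flat} if they all vanish. For analytic structures, and for structures of finite type, formal flatness implies flatness by the Cartan--K\"ahler and Frobenius theorems. For smooth structures of infinite type the problem is much harder. It contains the Newlander--Nirenberg theorem as one special case, and the answer becomes negative if the constant structure is replaced by an arbitrary transitive model \cite{GS,Conn}. The \emph{integrability theorem} asserts that formal flatness does imply flatness whenever the model is invariant under the translations of $\R^N$. It is the outcome of the work of Buttin--Molino, Pollack, Molino and Goldschmidt--Spencer \cite{BM,Pollack,Molino,GSp} (see \cite{Goldschmidt,AM} for expositions).

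This theorem does not apply to contact geometry, because a translation invariant distribution is involutive. There are two ways to bring contact manifolds into the theory of $G$-structures. Tortorella, Vitagliano and Yudilevich \cite{TVY} pass to the symplectization, and show that contact structures are the integrable \emph{homogeneous} $\mathrm{Sp}$-structures of a suitable degree (see also \cite{PSV}). Their integrability results are proved one structure group at a time. The older approach, due to Tanaka and Morimoto \cite{Tanaka,Morimoto}, replaces $\R^N$ by a nilpotent group, here the Heisenberg group (see also \cite{AM} for models on Lie groups). In that theory the formal obstructions are well understood, but the general equivalence theorem assumes either analyticity or finite type \cite{HM}. Elliptic pseudogroups are covered by the work of Malgrange \cite{Malgrange}. To our knowledge, no smooth integrability theorem for arbitrary structure groups was available in either approach. The purpose of this paper is to prove one.

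\subsection*{Contact $G$-Structures}

Let $(M,H)$ be a contact manifold of dimension $2n+1$. The bundle $H$ is conformally symplectic, and a \emph{contact $G$-structure} is a reduction of its structure group to a Lie subgroup $G$ of the conformal symplectic group. The model is the left-invariant such structure on the Heisenberg group. Our main result (Theorem \ref{thm:main}) covers these structures, and those of higher order as well:

\begin{quote}
\emph{Let $S_0$ be a left-invariant geometric structure of finite order on the Heisenberg group, whose formal infinitesimal automorphisms preserve the standard contact distribution. There is an integer $m$ such that every smooth structure that is equivalent to $S_0$ to order $m$ at each point is locally equivalent to $S_0$.}
\end{quote}

In particular, every formally flat contact $G$-structure is flat, and the integrability problem is solved for all Lie pseudogroups of contact transformations that contain the Heisenberg translations. The theorem also applies to homogeneous $G$-structures on symplectizations (Corollary \ref{cor:hom}).

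One might have expected the opposite answer. The classical theorem relies on the solvability of linear systems with constant coefficients, whereas the Heisenberg group carries Lewy's unsolvable operator \cite{Lewy}. In fact, we use that operator to show that the theorem fails for a two-step nilpotent group of dimension $7$, and for a transitive structure on a contact manifold of dimension $9$ (Theorem \ref{thm:counter}).

\subsection*{From Linear to Non-Linear Equations}

The proof has an analytic half and an algebraic half. The analytic half (Theorem \ref{thm:criterion}) concerns a left-invariant model on any Lie group. It says that formal flatness implies flatness as soon as the linearized complex is exact, in degrees one and two, on a single solid paraboloid.

We prove this by a Nash--Moser iteration on shrinking balls. Such iterations are well established in normal form problems \cite{Conn85,Webster,MMZ}, and the closest general result is Wang's rigidity theorem for PDEs with pseudogroup symmetry \cite{Wang}. Those works use homotopy operators with tame estimates. Here no estimate is assumed. The slices of the paraboloid are balls of all small radii, so the open mapping theorem controls the loss caused by shrinking the domain. Moreover, averaging over left translations gives smoothing operators that commute with the linearized complex, so an estimate in one norm is enough. Together with the Ehrenpreis--Malgrange theorem, this already proves the classical integrability theorem, without Jordan--H\"older sequences and without the classification of primitive pseudogroups.

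The algebraic half (Proposition \ref{prop:structure}) explains why Lewy's phenomenon does not arise. If the formal solutions of a left-invariant linear system on the Heisenberg group form a Lie algebra of contact vector fields containing the translations, then the system is an iterated extension of systems with constant coefficients, each in its own coordinates.

\subsection*{A Terminological Remark}

Throughout, \emph{flat} means locally equivalent to the chosen model. A flat contact $G$-structure is never integrable in the naive sense of admitting adapted coordinate frames on $M$. \emph{Smooth} means $C^\infty$, manifolds and Lie groups are second countable, and Lie subgroups need not be closed.

\subsection*{Outline of the Paper}

Section \ref{sec:models} sets up the integrability problem and its linearization. Section \ref{sec:criterion} contains the criterion, and Section \ref{sec:elementary} an algebraic condition under which it applies. In Section \ref{sec:contact} we verify this condition for contact structures and obtain the main theorem. Applications and counterexamples are collected in Section \ref{sec:examples}.

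\section{Structures and Their Models}\label{sec:models}

We use a notion of structure that is wide enough for all our examples. Let $\cF$ be a natural bundle of order $k\geq1$ on $N$-dimensional manifolds, that is, $\cF(M)$ is the bundle associated with the $k$-th order frame bundle of $M$ and a manifold $F$ on which the jet group acts. Let a Lie group $G$ act freely on $F$ from the right, commuting with the jet group.

A \textbf{structure of type $(\cF,G)$} on $M$ is a principal $G$-subbundle $S\subset\cF(M)$, possibly only immersed. When $\cF$ is a frame bundle we get the $G$-structures of order $k$. When $G$ is trivial we get tensor fields, distributions, and so on.

Let $K$ be a Lie group of dimension $N$, with unit $1$ and Lie algebra $\fk$. We trivialize $\cF(K)=K\times F$ by left translations. A \textbf{model} is a left-invariant structure $S_0=K\times y_0G$, with $y_0\in F$.

\begin{definition}
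A structure $S$ of type $(\cF,G)$ on $M$ is \textbf{$m$-flat at} $x\in M$ if there is a germ of diffeomorphism $\varphi:(K,1)\to(M,x)$ such that $\varphi^*S$ has a section with the same $m$-jet at $1$ as the constant section $y_0$. It is \textbf{$m$-flat} if this holds at every point, and \textbf{formally flat} if it is $m$-flat for all $m$. It is \textbf{flat} if, for every $x$, one can choose $\varphi$ with $\varphi^*S=S_0$ near $1$. We say that \textbf{the integrability theorem holds for $S_0$} if there is an integer $m$ such that every $m$-flat structure is flat.
\end{definition}

Fix exponential coordinates $x$ near $1$. Let $B_\rho$ be the closed ball $|x|\le\rho$, where $\rho\le r_0$ and $r_0<1$ is small. Functions on compact convex sets are smooth up to the boundary, and $|f|_j$ denotes the $C^j$-norm of $f$ on its domain.

Choose an embedding $\iota:Y\to F$ of a neighborhood $Y$ of $0\in\R^b$, with $\iota(0)=y_0$, such that $(y,g)\mapsto\iota(y)g$ is a local diffeomorphism at $(0,1)$. Write $\pi$ for the resulting projection of a neighborhood of $y_0$ to $Y$. A function $e$ with values in $Y$ defines a structure $S_e=\iota(e)G$, and $e=0$ gives the model. A $\fk$-valued function $u$, that is, a vector field, defines a map $\varphi_u(x)=x\exp u(x)$. If $j^ku$ and $e$ are small, then
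\begin{equation}\label{eq:action}
\varphi_u^*\,\iota(e)=\iota(e')\,\gamma,\qquad e'(x)=\Phi\bigl(x,j^ku(x),e(\varphi_u(x))\bigr).
\end{equation}
Here $\Phi$ is smooth and $\Phi(x,0,y)=y$, while $\gamma$ is a smooth $G$-valued function of the same arguments, equal to $1$ when $j^ku(x)=0$. In particular $\varphi_u^*S_e=S_{e'}$.

Let $U$ be the enveloping algebra of $\fk$, viewed as the algebra of left-invariant differential operators. The construction above commutes with left translations. Hence the linear operator
\[
Du=\frac{d}{d\lambda}\Big|_{\lambda=0}\Phi(x,\lambda j^ku,0)
\]
is a $b\times N$ matrix over $U$. Its formal solutions at $1$ are the formal vector fields whose lifts to $\cF(K)$ are tangent to $S_0$. They form the Lie algebra $\fL$ of \textbf{formal infinitesimal automorphisms} of $S_0$, which contains the right-invariant vector fields. The \textbf{module of the model} is the left $U$-module
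\[
\cM=U^N/U^bD .
\]
The pairing $(P,u)\mapsto (Pu)(1)$ identifies $\fL$ with the dual vector space of $\cM$. Since $U$ is Noetherian, we can extend $D$ to a resolution of $\cM$ by free modules of finite rank. We denote the next two matrices by $Q$ and $Q'$, so that $QD=0$ and $Q'Q=0$, and we let $\ell\ge1$ be a bound for the order of $Q$.

Formal flatness will be used through the following Bianchi-type identity.

\begin{lemma}\label{lem:bianchi}
There are $\epsilon_0>0$ and a class of functions $e:B_\rho\to Y$, called \textbf{admissible} and stable under restriction to smaller balls, with the following properties.
\begin{enumerate}
\item If $e$ is admissible, then $S_e$ is $\ell$-flat.
\item Let $e^\lambda$, $\lambda\in[0,1]$, be a $C^\ell$-continuous family such that $|e^\lambda|_\ell\le\epsilon_0$ and $S_{e^\lambda}$ is $\ell$-flat for all $\lambda$. If $e^0$ is admissible, or if $j^\ell e^0(1)=0$, then every $e^\lambda$ is admissible.
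\item If $e$ is admissible and $|e|_{j+\ell}\le\epsilon_0$, then $|Qe|_j\le C_j|e|_{j+\ell}^2$, with $C_j$ independent of $e$ and $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the manifold of $\ell$-jets at $1$ of sections of $\cF(K)$, and $j_0\in J$ the jet of $y_0$. The $(k+\ell)$-jets of diffeomorphisms fixing $1$ and the $\ell$-jets of maps $K\to G$ form a semidirect product, which is a Lie group acting on $J$. Let $\cO$ be the orbit of $j_0$. Write $J_xe\in J$ for the jet of $x'\mapsto\iota(e(xx'))$. Then $S_e$ is $\ell$-flat at $x$ if and only if $J_xe\in\cO$.

Take a small ball $O$ in a complement of the isotropy algebra of $j_0$, and a small submanifold $\mathcal T$ through $j_0$ complementary to the orbit. The map $(a,j)\mapsto\exp(a)j$ identifies $O\times\mathcal T$ with a neighborhood $\mathcal V$ of $j_0$, and $\cO\cap\mathcal V=O\times(\cO\cap\mathcal T)$. The sets $O\times\{j\}$ with $j\in\cO\cap\mathcal T$ are disjoint open subsets of the second countable manifold $\cO$. Hence $\cO\cap\mathcal T$ is countable.

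Call $e$ admissible if $J_xe\in O\times\{j_0\}$ for all $x$, and choose $\epsilon_0$ so that $|j^\ell e(x)|\le\epsilon_0$ implies $J_xe\in\mathcal V$. Property (1) is clear. In (2), the $\mathcal T$-component of $J_xe^\lambda$ is continuous in $(x,\lambda)$ and takes countably many values. It is therefore constant, and equal to $j_0$.

For (3), define a function on $\mathcal V$ by $q(j^\ell\sigma)=Q(\pi\circ\sigma)(1)$. It vanishes at $j_0$, and its differential vanishes on $T_{j_0}\cO$. Indeed, $\pi\circ\sigma$ is unchanged when $\sigma$ is multiplied by a $G$-valued function close to $1$, and the derivative of $q$ in the direction given by a vector field $u$ is $(QDu)(1)=0$. Hence the composition $R$ of $q$ with the projection $\mathcal V\to O\times\{j_0\}$ vanishes at $j_0$ together with its differential. For admissible $e$, the left-invariance of $Q$ gives
\[
Qe(x)=q(J_xe)=R(J_xe).
\]
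The right hand side is a smooth function of $(x,j^\ell e(x))$ that vanishes to second order where $j^\ell e(x)=0$. The estimate follows from the chain rule.
\end{proof}

\section{An Integrability Criterion}\label{sec:criterion}

Consider the solid paraboloid
\[
\Pi=\{(x,\tau)\in B_{r_0}\times\R\;:\;|x|^2\le\tau\le r_0^2\}.
\]
The algebra $U$ acts on the Fr\'echet space $\cA=C^\infty(\Pi)$, with $\tau$ as a parameter.

\begin{theorem}\label{thm:criterion}
Let $S_0$ be a model on a Lie group $K$, and let $\cM$ be its module. If
\[
\Ext^1_U(\cM,\cA)=\Ext^2_U(\cM,\cA)=0
\]
for some $r_0$, then the integrability theorem holds for $S_0$.
\end{theorem}

The hypothesis says that $\ker Q=\operatorname{im}D$ and $\ker Q'=\operatorname{im}Q$ on vectors with entries in $\cA$. We assume it for the rest of this section. The constants $C,C_j$ depend only on the model, on the choices made so far, and on the index $j$. We first solve the linearized problem approximately.

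\begin{lemma}\label{lem:linear}
There is an integer $d$ with the following property. Let $t\ge1$, $\delta=t^{-1/2}$ and $2\delta<\rho\le r_0$. For every smooth $e:B_\rho\to\R^b$ there is a smooth $u:B_{\rho-2\delta}\to\fk$ such that, for all $j$ and $s$,
\begin{equation}\label{eq:linear}
|u|_j\le C_j\,t^{j+d}|e|_d,\qquad |e+Du|_0\le C_s\,t^{-s}|e|_s+C\,t^d|Qe|_d .
\end{equation}
\end{lemma}

\begin{proof}
On $\cA$, the operators $D$ and $Q$ have closed range. By the open mapping theorem there is $d_1$ such that every $f'\in\ker Q$ can be written as $Dw$ with $|w|_0\le C|f'|_{d_1}$. For the same reason there is $d_2$ such that, for every $f\in\cA^b$, some $f''$ satisfies $Qf''=Qf$ and $|f''|_{d_1}\le C|Qf|_{d_2}$. Take $f'=f-f''$ and $d=d_1+d_2+\ell$. We obtain $w\in\cA^N$ with
\[
|w|_0\le C|f|_d,\qquad |f-Dw|_0\le C|Qf|_d .
\]

Choose a function $\chi(\tau)$ that equals $1$ for $\tau\le(\rho-\delta)^2$, vanishes for $\tau\ge(\rho-\delta)^2+\delta^2$, and satisfies $|\chi|_d\le Ct^d$. Since $(\rho-\delta)^2+\delta^2<\rho^2$, the product $f=\chi(\tau)e(x)$, extended by zero, is smooth on $\Pi$. Moreover $Qf=\chi\,Qe$. Restricting $w$ to the slice $\tau=(\rho-\delta)^2$, we get a smooth function $v$ on $B_{\rho-\delta}$ with
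\begin{equation}\label{eq:slice}
|v|_0\le Ct^d|e|_d,\qquad|e-Dv|_0\le Ct^d|Qe|_d .
\end{equation}

Next we smooth $v$. Let $\kappa$ be a Schwartz function on $\fk$ with integral $1$, all of whose higher moments vanish. Let $\chi_0$ be a cut-off function that equals $1$ near $0\in\fk$ and is supported in a small ball. Put
\[
T_tf(x)=\int f(\exp(y)x)\,\kappa_t(y)\,dy,\qquad\kappa_t(y)=t^N\kappa(ty)\,\chi_0(y/\delta).
\]
If the support of $\chi_0$ is small enough, then $T_t$ takes functions on a ball to functions on the ball whose radius is smaller by $\delta$. It commutes with $D$, because $D$ is left-invariant. Furthermore,
\begin{equation}\label{eq:smoothing}
|T_tf|_j\le C_jt^j|f|_0,\qquad|f-T_tf|_0\le C_st^{-s}|f|_s .
\end{equation}
For the first estimate, use $\exp(y)x$ as the variable of integration and differentiate the kernel. For the second, expand $f(\exp(y)x)$ in $y$ by Taylor's formula. The moments of $\kappa_t$ differ from those of the Dirac measure by $O(t^{-\infty})$, and $\int|y|^s|\kappa_t(y)|\,dy\le C_st^{-s}$.

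Now set $u=-T_tv$. Then $e+Du=(e-T_te)+T_t(e-Dv)$, and \eqref{eq:linear} follows from \eqref{eq:slice} and \eqref{eq:smoothing}.
\end{proof}

The iteration will take place on balls with radii between $r/2$ and $r$, for a small $r$ to be chosen later. We write $c_s$ for constants that may depend on $r$ as well, but are bounded, for each $s$, by a fixed power of $1/r$ as $r\to0$. On such balls we have the standard inequalities
\begin{equation}\label{eq:tame}
\begin{aligned}
|f|_j&\le c_s\,t^j\bigl(|f|_0+t^{-s}|f|_s\bigr)&&\text{for } j\le s,\ t\ge1,\\
|f\circ\varphi|_s&\le c_s\bigl(|f|_s+|f|_1|\varphi|_s\bigr)&&\text{for } |\varphi|_1\le C,\\
|\Phi(x,w(x))|_s&\le c_s\bigl(1+|w|_s\bigr)&&\text{for } |w|_0\text{ small}.
\end{aligned}
\end{equation}
See \cite[Appendix A]{HGeodesy} for the unit ball. The dependence on $r$ is obtained by rescaling. From now on, $h=d+k+\ell+1$.

\begin{lemma}\label{lem:step}
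Let $r$ be small enough, $\delta=t^{-1/2}$, and $r/2\le\rho-2\delta<\rho\le r$. Let $e$ be admissible on $B_\rho$ with $|e|_h\le t^{-h}$, and let $u$ be given by Lemma \ref{lem:linear}. Then $|u|_{k+\ell}\le C/t$, the map $\varphi_u$ sends $B_{\rho-2\delta}$ into $B_\rho$, and the function $e'$ in \eqref{eq:action} is admissible on $B_{\rho-2\delta}$. For all $s\geq h$,
\begin{equation}\label{eq:step}
|e'|_0\le C_st^{-s}|e|_s+Ct^{2h}|e|_h^2,\qquad|e'|_s\le c_s\bigl(|e|_s+t^s\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Note that $t\ge16/r^2$ is large. The bound on $u$ follows from \eqref{eq:linear}, and it gives $|\varphi_u-\id|_0\le C/t\le\delta$. Replacing $u$ by $\lambda u$ in \eqref{eq:action}, we get a path $e^\lambda$ from $e$ to $e'$ with $|e^\lambda|_\ell\le C/t$. Each $S_{e^\lambda}$ is a pull-back of $S_e$, hence $\ell$-flat. So $e'$ is admissible by Lemma \ref{lem:bianchi}(2).

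Taylor's formula for $\Phi$, together with $|e\circ\varphi_u-e|_0\le C|e|_1|u|_0$, gives
\[
|e'-e-Du|_0\le C\bigl(|u|_k+|e|_1\bigr)^2\le Ct^{2h}|e|_h^2 .
\]
By Lemma \ref{lem:bianchi}(3) we have $|Qe|_d\le C|e|_h^2$. The first estimate now follows from \eqref{eq:linear}. By \eqref{eq:tame},
\[
|e'|_s\le c_s\bigl(1+|e|_s+|u|_{s+k}\bigr),
\]
and $|u|_{s+k}\le C_st^{s+k+d-h}\le C_st^s$. This proves the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We apply Lemma \ref{lem:step} repeatedly, with
\[
t_{\nu+1}=t_\nu^{3/2},\qquad\rho_0=r,\qquad\rho_{\nu+1}=\rho_\nu-2t_\nu^{-1/2}.
\]
This produces functions $e_\nu$ on $B_{\rho_\nu}$, vector fields $u_\nu$ and maps $\varphi_\nu=\varphi_{u_\nu}$. For a given $s\ge h$, put $\alpha_\nu=|e_\nu|_0$ and $\beta_\nu=t_\nu^{-s}|e_\nu|_s$. By \eqref{eq:tame},
\begin{equation}\label{eq:interp}
|e_\nu|_h\le c_st_\nu^h(\alpha_\nu+\beta_\nu).
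\end{equation}
Whenever the lemma applies to $e_\nu$, we therefore have
\begin{equation}\label{eq:recursion}
\alpha_{\nu+1}\le c_s\bigl(\beta_\nu+t_\nu^{4h}(\alpha_\nu+\beta_\nu)^2\bigr),\qquad
\beta_{\nu+1}\le c_st_\nu^{-s/2}(1+\beta_\nu).
\end{equation}
We use the same constant $c_s$ in these three inequalities.

\smallskip
\emph{Choice of the constants.} Let $a=8h+2$ and $s=6a+2$. Choose an integer $A\ge4$ such that $r^{-A}\ge5c_s$ for all small $r$. Put $t_0=r^{-A}$ and $m=aA$. The integer $m$ exceeds $\ell$ and depends only on the model. For small $r$, all the radii $\rho_\nu$ exceed $r/2$.

Let $S$ be an $m$-flat structure. Around any given point we can identify $S$ with a structure $S_{e_0}$ such that $j^me_0(1)=0$. On $B_r$ we have $|e_0|_0=O(r^{m+1})$ and $|e_0|_s=O(1)$ as $r\to0$. Fix $r$ so small that $e_0$ is admissible, by Lemma \ref{lem:bianchi}(2), and that
\begin{equation}\label{eq:induction}
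\alpha_\nu\le t_\nu^{-a},\qquad\beta_\nu\le t_\nu^{-2a}
\end{equation}
holds for $\nu=0$.

If \eqref{eq:induction} holds for some $\nu$, then \eqref{eq:interp} gives $|e_\nu|_h\le t_\nu^{h+1-a}\le t_\nu^{-h}$, so Lemma \ref{lem:step} applies. By \eqref{eq:recursion},
\[
\alpha_{\nu+1}\le5c_st_\nu^{4h-2a}\le t_\nu^{-3a/2}=t_{\nu+1}^{-a},\qquad
\beta_{\nu+1}\le2c_st_\nu^{-3a-1}\le t_{\nu+1}^{-2a}.
\]
Thus the iteration never stops, and \eqref{eq:induction} holds for all $\nu$.

\smallskip
\emph{Higher derivatives.} Now $r$ is fixed, and we use \eqref{eq:recursion} with arbitrary $s$. The second inequality shows first that $\beta_\nu$ is bounded, and then that $\beta_\nu=O(t_\nu^{-s/3})$. Suppose that $\alpha_\nu=O(t_\nu^{-a'})$ for some $a'\ge a$. For large $s$, the first inequality gives
\[
\alpha_{\nu+1}=O\bigl(t_\nu^{4h-2a'}\bigr)=O\bigl(t_{\nu+1}^{-a'-2/3}\bigr).
\]
By induction on $a'$, the sequence $\alpha_\nu$ decays faster than every power of $t_\nu$. By \eqref{eq:interp} and \eqref{eq:linear}, so do $|e_\nu|_h$ and $|u_\nu|_j$, for every $j$.

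\smallskip
\emph{Convergence.} Let $\psi_\nu=\varphi_0\circ\dots\circ\varphi_{\nu-1}:B_{\rho_\nu}\to B_r$. Since $|\varphi_\nu-\id|_1\le C/t_\nu$, we have $|\psi_\nu-\id|_1\le C/t_0$. By \eqref{eq:tame}, each $|\psi_\nu|_j$ grows at most geometrically in $\nu$. Hence
\[
|\psi_{\nu+1}-\psi_\nu|_j=O\bigl(|\psi_\nu|_{j+1}|u_\nu|_j\bigr)
\]
is summable, and $\psi_\nu$ converges in $C^\infty(B_{r/2})$ to a map $\psi$ with $|\psi-\id|_1\le Cr^4$. If $r$ was chosen small enough, then $\psi$ is a diffeomorphism from the interior of $B_{r/2}$ onto a neighborhood of $1$.

By \eqref{eq:action}, $\psi_\nu^*\iota(e_0)=\iota(e_\nu)g_\nu$, where $g_0=1$ and $g_{\nu+1}=\gamma_\nu\cdot(g_\nu\circ\varphi_\nu)$. In a left-invariant metric on $G$, the distance of $\gamma_\nu$ from $1$ is at most $C/t_\nu$. So the $g_\nu$ take values in a fixed compact subset of $G$. Passing to a convergent subsequence at each point, we see that $\psi^*\iota(e_0)$ takes values in $y_0G$. This means that $\psi^*S_{e_0}=S_0$. Composing $\psi$ with a left translation, we may also arrange that $\psi(1)=1$.
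\end{proof}

\section{Elementary Modules}\label{sec:elementary}

To apply the criterion we need a supply of solvable linear systems. Our source is the Ehrenpreis--Malgrange theorem for compact convex sets.

\begin{theorem}[see \cite{Lomadze} and {\cite[Section 7.6]{HSCV}}]\label{thm:EM}
If $\Omega\subset\R^p$ is compact and convex, with non-empty interior, then $C^\infty(\Omega)$ is an injective module over $\R[\partial_1,\dots,\partial_p]$.
\end{theorem}

This result is more often stated for open sets, so we recall how the compact case follows from \cite{HSCV}. The dual of $C^\infty(\Omega)$ consists of the distributions supported in $\Omega$. Their Fourier transforms are the entire functions bounded by $C(1+|\zeta|)^j\exp H_\Omega(\operatorname{Im}\zeta)$ for some $C$ and $j$, where $H_\Omega$ is the support function. By \cite[Theorem 7.6.11]{HSCV}, if a vector of such functions is the image of an entire vector under a polynomial matrix, then it is the image of a vector in the same class. Hence the transpose of the complex defined by a free resolution is exact in positive degrees and has weakly closed ranges. One concludes by duality.

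\begin{definition}
A $U$-module is \textbf{elementary} if it is isomorphic to $U\otimes_{U(\fh)}\mathcal E$, where $\fh\subset\fk$ is a subalgebra and $\mathcal E$ is a finitely generated $U(\fh)$-module annihilated by $[\fh,\fh]$. An \textbf{elementary filtration} of a $U$-module is a finite filtration by submodules whose successive quotients are elementary.
\end{definition}

We will meet two kinds of elementary modules: finitely generated modules annihilated by $[\fk,\fk]$, and modules induced from abelian subalgebras.

\begin{lemma}\label{lem:elementary}
If $\cN$ is elementary, then $\Ext_U^i(\cN,\cA)=0$ for all $i>0$ and all sufficiently small $r_0$.
\end{lemma}

\begin{proof}
Write $\cN=U\otimes_{U(\fh)}\mathcal E$. Choose a basis $(b_j)$ of $[\fh,\fh]$. Complete it by $(a_i)$ to a basis of $\fh$, and then by $(c_l)$ to a basis of $\fk$. We use the coordinates
\[
(\gamma,\alpha,\beta)\mapsto\exp(\gamma\cdot c)\exp(\alpha\cdot a)\exp(\beta\cdot b)
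\]
near $1$. The left-invariant fields $b_j$ span the same distribution as the $\partial_{\beta_j}$. Since $\fh/[\fh,\fh]$ is abelian, $a_i\equiv\partial_{\alpha_i}$ modulo this distribution.

Let $\cD$ be the ring of differential operators with smooth coefficients on $B_{r_0}$, and $\mathcal R=\R[\partial_\gamma,\partial_\alpha,\partial_\beta]$. Consider the left ideal
\[
\mathcal J=\sum_j\cD\, b_j=\sum_j\cD\,\partial_{\beta_j}.
\]
It is stable under right multiplication by the $\partial_{\alpha_i}$. By induction on the degree, $P(a)\equiv P(\partial_\alpha)$ modulo $\mathcal J$ for every polynomial $P$, in any ordering of the factors. Now let $P$ be a $q\times p$ presentation matrix of $\mathcal E$ over the polynomial ring $U(\fh/[\fh,\fh])$. Then
\[
\cD\otimes_U\cN=\cD^p\big/\bigl(\mathcal J^{\oplus p}+\cD^qP(\partial_\alpha)\bigr)=\cD\otimes_{\mathcal R}\cN'
\]
for a finitely generated $\mathcal R$-module $\cN'$. The ring $\cD$ is free as a right module over both $U$ and $\mathcal R$, and $\cA$ is a $\cD$-module. Therefore
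\begin{align*}
\Ext^i_U(\cN,\cA)&=\Ext^i_{\cD}(\cD\otimes_U\cN,\cA)=\Ext^i_{\mathcal R}(\cN',\cA)\\
&=\Ext^i_{\mathcal R[\partial_\tau]}\bigl(\mathcal R[\partial_\tau]\otimes_{\mathcal R}\cN',\cA\bigr).
\end{align*}
The function $|x|^2$ has a non-degenerate minimum at $1$, so it is convex near $1$ in every coordinate system. Hence, for small $r_0$, the set $\Pi$ is convex in the coordinates $(\gamma,\alpha,\beta,\tau)$. The last group vanishes by Theorem \ref{thm:EM}.
\end{proof}

\begin{theorem}\label{thm:elementary}
If the module of a model $S_0$ has an elementary filtration, then the integrability theorem holds for $S_0$.
\end{theorem}

\begin{proof}
Choose $r_0$ small enough for each of the finitely many quotients. By Lemma \ref{lem:elementary} and the long exact sequence of $\Ext$, the hypothesis of Theorem \ref{thm:criterion} is satisfied.
\end{proof}

\begin{remark}
When $K=\R^N$, every finitely generated module is elementary. So Theorem \ref{thm:elementary} contains the classical integrability theorem of \cite{Molino,GSp}.
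\end{remark}

\section{The Integrability Theorem in Contact Geometry}\label{sec:contact}

Let $(V,\omega)$ be a symplectic vector space of dimension $2n\ge2$. In this section $K$ is the Heisenberg group, with Lie algebra $\fk=V\oplus\R Z$, where $Z$ is central and $[v,w]=\omega(v,w)Z$. We regard $a\in\fk$ as a left-invariant vector field, and write $\hat a$ for the right-invariant one. In exponential coordinates $(x,z)\in V\times\R$,
\[
v=\partial_v+\tfrac12\omega(x,v)\partial_z,\qquad
\hat v=\partial_v-\tfrac12\omega(x,v)\partial_z,\qquad
Z=\hat Z=\partial_z .
\]
Let $\theta$ be the left-invariant $1$-form with $\theta(V)=0$ and $\theta(Z)=1$. Its kernel is the standard contact distribution. A \textbf{contact model} is a model on $K$ whose formal infinitesimal automorphisms preserve $\ker\theta$.

\begin{theorem}\label{thm:main}
The integrability theorem holds for every contact model.
\end{theorem}

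By Theorem \ref{thm:elementary}, it is enough to construct an elementary filtration of $\cM$. As a preparation, we describe $\cM$ in terms of Hamiltonians.

The contact vector field with Hamiltonian $f$ is $X_f=fZ+Y_f$, where the $V$-valued function $Y_f$ is defined by
\begin{equation}\label{eq:ham}
\omega(Y_f,v)=vf\qquad\text{for all }v\in V.
\end{equation}
For $a\in\fk$, let $aY_f$ denote the derivative of the function $Y_f$ along $a$. A direct computation gives
\begin{equation}\label{eq:brackets}
[a,X_f]=\theta(a)(Zf)Z+aY_f,\qquad
\{f,g\}:=\theta([X_f,X_g])=fZg-gZf+Y_fg .
\end{equation}
The Hamiltonians of the right-invariant fields are the affine functions of $x$.

Fix a contact model. The map $X\mapsto\theta(X)$ is injective on $\fL$. It is the transpose of a homomorphism $U\to\cM$, which is therefore surjective. Thus $\cM=U/I$ for a left ideal $I$, and we identify $\fL$ with
\[
I^\perp=\{f\in\R[[x,z]]\;:\;(Pf)(1)=0\ \text{ for all }P\in I\}.
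\]
This is a closed subalgebra of $\R[[x,z]]$ for the bracket $\{\,,\}$, and it contains the affine functions of $x$. Its annihilator in $U$ is $I$. Since $(aPf)(1)=(P\hat af)(1)$, the transpose of the action of $a\in\fk$ on $\cM$ is the action of $\hat a$ on $\fL$.

Give $x$ weight $1$ and $z$ weight $2$, and grade $U$ by giving $V$ weight $1$ and $Z$ weight $2$. Let $\gr\fL$ be the span of the lowest weight components of the elements of $\fL$, and $\gr I$ the span of the highest weight components of the elements of $I$. In each weight, these two spaces are annihilators of each other. The bracket is homogeneous of weight $-2$, so $\gr\fL$ is a Lie algebra of polynomials.

If $f$ is homogeneous of weight $2$, then $Y_f$ is a linear map $V\to V$. This identifies the polynomials of weight $2$ with $\mathfrak{csp}(V)$, and the quadratic forms in $x$ with $\mathfrak{sp}(V)$.

Our main tool is the set of characteristics
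\[
\Sigma=\{\xi\in V_\C^*\;:\;\xi^j\in(\gr\fL)_\C\ \text{ for all }j\ge0\}.
\]
(The use of characteristics to analyze Lie algebras of infinite type goes back to \cite{GQS}.) If $P\in U$ is homogeneous of weight $j$ and $\overline P$ is its image in $U/ZU=\operatorname{Sym}V$, then $(P\xi^j)(1)=j!\,\overline P(\xi)$. So $\Sigma$ is the algebraic cone defined by the image of $\gr I$ in $\operatorname{Sym}V$. We denote the induced symplectic form on $V^*_\C$ by $\omega$ as well.

\begin{lemma}\label{lem:char}
Suppose that $Z^j\notin I$ for all $j$. Then there is an isotropic subspace $W\subset V$, with symplectic orthogonal $W^\omega$, such that
\begin{enumerate}
\item $\gr\fL$ contains all polynomial functions on $V/W$,
\item $vw\in I$ for all $v\in W^\omega$ and $w\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\Sigma$ contains a coisotropic variety. By assumption, the cyclic $U_\C[Z^{-1}]$-module $\cM_\C[Z^{-1}]$ is non-zero, so it has a simple quotient. This quotient has at most countable dimension over $\C$. By Schur's lemma, $Z$ acts on it as a scalar $\lambda\ne0$. Hence $I$ generates a proper left ideal in the Weyl algebra $U_\C/(Z-\lambda)$. The characteristic variety of this ideal, for the filtration by degree in $V$, is non-empty and contained in $\Sigma$. By the involutivity theorem \cite{Gabber}, its tangent spaces at smooth points are coisotropic. Let $\Sigma_1$ be an irreducible component of $\Sigma$ that contains one of its components. Then $\Sigma_1$ is a cone of dimension at least $n$, and its linear span is coisotropic.

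Next, let $f\in(\gr\fL)_\C$ have weight $2$. The operator $\{f,\cdot\}$ preserves each homogeneous component of $(\gr\fL)_\C$. On polynomials in $x$, it acts as the linear vector field $Y_f$ minus the constant $Zf$. Exponentiating, we see that
\begin{equation}\label{eq:invariance}
\eta\in\Sigma\quad\Longrightarrow\quad\eta\circ\exp(Y_f)\in\Sigma .
\end{equation}
Taking for $f$ the multiples of $\xi^2$, with $\xi\in\Sigma$, we get $\eta+\C\,\omega(\xi,\eta)\xi\subset\Sigma$. Consequently, if $\xi,\eta\in\Sigma$ and $\omega(\xi,\eta)\ne0$, then $\Sigma$ contains the plane spanned by $\xi$ and $\eta$.

If $\omega$ vanishes on $\Sigma_1\times\Sigma_1$, then the span of $\Sigma_1$ is Lagrangian, and it equals $\Sigma_1$ for dimension reasons. Otherwise, $\xi+\eta\in\Sigma$ for a Zariski dense set of pairs in $\Sigma_1\times\Sigma_1$. The closure of $\Sigma_1+\Sigma_1$ is then an irreducible subset of $\Sigma$ containing $\Sigma_1$, so it equals $\Sigma_1$. In both cases $\Sigma_1$ is a coisotropic linear subspace.

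A point $\eta\in\Sigma\setminus\Sigma_1$ could not be orthogonal to $\Sigma_1$. We would then have $\Sigma_1+\C\eta\subset\Sigma$, contradicting the maximality of $\Sigma_1$. So $\Sigma=\Sigma_1$. Since $\Sigma$ is stable under conjugation, it is the complexified annihilator of a real isotropic subspace $W$. Statement (1) follows, because the powers of linear forms span all polynomials.

For (2), let $f\in\fL$, and let $f_2$ be its component of weight $2$. As $\fL$ contains the polynomials of weight at most $1$, we have $f_2\in\gr\fL$. By \eqref{eq:invariance}, applied to the multiples of $f_2$, the map $Y_{f_2}$ preserves $W$. For $w\in W$ and $v\in W^\omega$, the fields $v$ and $w$ commute, and \eqref{eq:ham} gives
\[
(vwf)(1)=(wvf_2)(1)=\omega(Y_{f_2}(w),v)=0.\qedhere
\]
\end{proof}

The next lemma deals with the case $W=0$. We will apply it to a smaller Heisenberg group.

\begin{lemma}\label{lem:full}
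Let $\fL^0\subset\R[[x,z]]$ be a closed subalgebra containing the affine functions of $x$, and suppose that $\gr\fL^0\supset\R[x]$. Then either $\fL^0=\R[[x,z]]$, or there is $v_0\in V$ such that
\[
\bigl(v(Z+v_0)f\bigr)(1)=0\qquad\text{for all }v\in V,\ f\in\fL^0 .
\]
\end{lemma}

\begin{proof}
Suppose first that some element of weight $3$ in $\gr\fL^0$ depends on $z$. Subtracting a cubic polynomial in $x$, we get $z\xi\in\gr\fL^0$ for a non-zero $\xi\in V^*$. The function $Y_\xi$ is a non-zero constant vector. By \eqref{eq:brackets}, for $\phi\in\R[x]$,
\[
\{z\xi,z^j\phi\}=z^{j+1}\,Y_\xi\phi+(\text{terms of degree at most $j$ in $z$}).
\]
The directional derivative $Y_\xi$ is surjective on $\R[x]$. By induction on $j$, the algebra $\gr\fL^0$ contains all polynomials. Since $\fL^0$ is closed, $\fL^0=\R[[x,z]]$.

Suppose now that all elements of weight $3$ in $\gr\fL^0$ are independent of $z$. For $f\in\fL^0$, define $A_f\in\mathfrak{gl}(\fk)$ by $A_f(a)=[a,X_f](1)$. This vanishes for affine functions of $x$. So the $A_f$ form a Lie algebra $\mathfrak g$, namely the linear isotropy algebra of $\fL^0$. By \eqref{eq:brackets}, $A_f$ preserves $V$ and acts on it as $Y_{f_2}$.

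If $f$ has only components of weight at least $3$, then $(Zf)(1)=0$, and $(Zvf)(1)=0$ for all $v\in V$ by our assumption. Hence $A_f=0$. It follows that restriction to $V$ embeds $\mathfrak g$ in $\mathfrak{csp}(V)$. The image contains $\mathfrak{sp}(V)$, which we may therefore regard as an ideal of $\mathfrak g$.

By complete reducibility, the vectors of $\fk$ annihilated by this ideal form a line complementary to $V$. The line is $\mathfrak g$-invariant. Let $E=Z+v_0$ span it. By \eqref{eq:brackets}, the condition $A_f(E)\in\R E$ says that $EY_f=(Zf)v_0$ at the point $1$. Pairing with $v\in V$, we get
\[
(Evf)(1)=\omega(v_0,v)(Zf)(1).
\]
Since $Ev-vE=\omega(v_0,v)Z$, this means that $(vEf)(1)=0$.
\end{proof}

\begin{proposition}\label{prop:structure}
The module $\cM=U/I$ of a contact model has an elementary filtration.
\end{proposition}

\begin{proof}
If $Z^j\in I$ for some $j$, then the submodules $Z^i\cM$ form a finite filtration. Its quotients are annihilated by $Z$, hence elementary. Otherwise, let $W$ be as in Lemma \ref{lem:char}, and let $w_1,\dots,w_p$ be a basis of $W$.

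\smallskip
\emph{The case $p=n$.} Here $W^\omega=W$. Filter $\cM$ by the submodules generated by the classes of $w_1,\dots,w_i$, for $i\le n$, followed by $\cM$ itself. By Lemma \ref{lem:char}(2), each quotient is generated by one element annihilated by $W$. It is therefore enough to treat quotients of $\cN=U/UW$.

The module $\cN$ itself is elementary. Choose a basis $y_1,\dots,y_n$ of a Lagrangian complement of $W$, with $\omega(w_i,y_j)=\delta_{ij}$. Then $\cN=\R[y_1,\dots,y_n,Z]$, and $w_i$ acts as $Z\,\partial/\partial y_i$. So every non-zero submodule contains a non-zero polynomial in $Z$ alone. Factoring this polynomial, we see that a proper quotient of $\cN$ is an iterated extension of quotients of modules $\cN/P(Z)\cN$, with $P$ monic and irreducible.

If $P(Z)=Z$, then all quotients of $\cN/P(Z)\cN$ are elementary. If not, then $Z$ is invertible in the field $\mathcal E=\R[Z]/(P)$. The module $\cN/P(Z)\cN=\mathcal E[y_1,\dots,y_n]$ is then simple. It is induced from the module $\mathcal E$ over the abelian subalgebra $W\oplus\R Z$, so it is elementary.

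\smallskip
\emph{The case $p<n$.} Write $V=W'\oplus V'\oplus W$, where $W^\omega=V'\oplus W$, and $W'$ is isotropic and orthogonal to $V'$. The space $V'$ is symplectic and non-zero. Hence $W^\omega$ generates the subalgebra $\fa=W^\omega\oplus\R Z$, which is an ideal of codimension $p$ in $\fk$. We will use twice the following consequence: in any $U$-module, a vector annihilated by $W^\omega$ generates a submodule annihilated by $\fa$.

Let $\cM_1\subset\cM$ be generated by the classes of the $w_i$. By Lemma \ref{lem:char}(2), $\fa\cM_1=0$. In particular, $\cM_1$ is elementary. The quotient $\cM'=\cM/\cM_1$ is $U/I'$, with $I'=I+UW$, and its dual is
\[
\fL'=\{f\in\fL\;:\;wf=0\ \text{ for all }w\in W\}.
\]
Transposing the relation $\fa\cM_1=0$, we get
\begin{equation}\label{eq:into}
\hat v\,\fL\subset\fL'\qquad\text{for all }v\in V' .
\end{equation}

Let $K'\subset K$ be the Heisenberg subgroup with Lie algebra $\fk'=V'\oplus\R Z$ and coordinates $(x',z')$. Write the elements of $K$ as $\exp(q)\,k'\exp(w)$, with $q\in W'$, $k'\in K'$ and $w\in W$. The formal series annihilated by $W$ are then the elements of $\R[[q,x',z']]$. Since $\fk'$ commutes with $W$, its left-invariant fields act on the factor $k'$ only. If $f$ is annihilated by $W$, then $Y_f$ takes values in $W^\omega$. It follows from \eqref{eq:brackets} that $\R[[q,x',z']]$ is a subalgebra, whose bracket is that of $K'$, with $q$ as a parameter.

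Thus $\fL^0=\fL'|_{q=0}$ is a subalgebra of $\R[[x',z']]$ containing the affine functions of $x'$. It is closed, being the annihilator of $I'\cap U(\fk')$. We claim that $\gr\fL^0\supset\R[x']$. A non-zero homogeneous $\phi\in\R[x']$ can be written as $\partial_v\phi_1$, with $v\in V'$ and $\phi_1\in\R[x']$ homogeneous. By Lemma \ref{lem:char}(1), $\phi_1$ is the lowest component of some $f\in\fL$. By \eqref{eq:into}, $\hat vf\in\fL'$, and the lowest component of $\hat vf|_{q=0}$ is $\phi$. This proves the claim. So Lemma \ref{lem:full} applies to $\fL^0$, and there are two possibilities.

Suppose that $\fL^0=\R[[x',z']]$. The coordinates $q_i$ are linear functions of $x$ annihilated by $W$, so they belong to $\fL'$. We have $\{q_i,f\}=q_iZf$ for $f\in\fL'$. Given $g\in\R[[x',z']]$ and a multi-index $\mu$, choose $f\in\fL'$ with $Z^{|\mu|}f|_{q=0}=g$. Then $\fL'$ contains
\[
q^\mu Z^{|\mu|}f=q^\mu g+O\bigl(|q|^{|\mu|+1}\bigr).
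\]
As $\fL'$ is closed, it equals $\R[[q,x',z']]$. Hence $\cM'=U/UW$, which is elementary.

In the remaining case there is $E=Z+v_0$, with $v_0\in V'$, such that $vE\in I'$ for all $v\in V'$. We also have $wE=Ew\in I'$ for $w\in W$. So the class of $E$ generates a submodule $\cM_2\subset\cM'$ annihilated by $\fa$, and $\cM_2$ is elementary. The module $\cM'/\cM_2$ is a quotient of
\[
\cN=U/U(W\oplus\R E),
\]
which is elementary because $W\oplus\R E$ is abelian. It remains to prove that $\cM'/\cM_2=\cN$.

For this we compare Gelfand--Kirillov dimensions. Recall that the dimension of an extension of finitely generated $U$-modules is the larger of the two dimensions \cite[Chapter 8]{MR}. By Lemma \ref{lem:char}(1), $\cM$ has dimension at least $2n-p$. The modules $\cM_1$ and $\cM_2$ are finitely generated over $\operatorname{Sym}(\fk/\fa)$, so their dimension is at most $p<2n-p$. Hence $\cM'/\cM_2$ has dimension at least $2n-p$. On the other hand, the graded module associated with $\cN$, for the usual filtration of $U$, is a polynomial ring in $2n-p$ variables. So every proper quotient of $\cN$ has dimension less than $2n-p$. We conclude that $\cM'/\cM_2=\cN$.
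\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Proposition \ref{prop:structure} and Theorem \ref{thm:elementary}.
\end{proof}

\section{Examples and Counterexamples}\label{sec:examples}

\subsection{Contact $G$-structures and pseudogroups}

Let $G$ be a Lie subgroup of the conformal symplectic group of $V$. A contact $G$-structure is a structure of type $(\cF,G)$, where $\cF(M)$ is the bundle of injective linear maps $V\to T_xM$. Its model is generated by the inclusion $V\to\fk$. Taking the image of a linear map sends this model to $\ker\theta$, so it is a contact model.

Similarly, let $\Gamma$ be a Lie pseudogroup of order $k\geq1$ of contact transformations of the Heisenberg group, containing the left translations. The $k$-jets at $1$ of the elements of $\Gamma$ form a contact model in the $k$-th order frame bundle. The flat structures are those that come from an atlas with transition maps in $\Gamma$. Theorem \ref{thm:main} gives the following.

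\begin{corollary}
For every $G$, a formally flat contact $G$-structure is flat. For every Lie pseudogroup $\Gamma$ of contact transformations containing the Heisenberg translations, a formally flat almost $\Gamma$-structure comes from a $\Gamma$-atlas.
\end{corollary}

\begin{example}
Use Darboux coordinates, in which $\theta=du-p_i\,dq^i$. Let $\mathfrak g$ be any linear space of symmetric $n\times n$ matrices, and let $G$ consist of the maps $(q,p)\mapsto(q,p+Bq)$ with $B\in\mathfrak g$. Every function $f(q)$ whose Hessian takes values in $\mathfrak g$ is the Hamiltonian of an infinitesimal automorphism of the model. So every scalar system of homogeneous second order equations with constant coefficients occurs in this way. In general, these models are neither elliptic nor of finite type.
\end{example}

\subsection{Homogeneous $G$-structures}

We use the terminology of \cite{TVY}. The symplectization $\{\lambda\theta:\lambda\ne0\}\subset T^*K$ of the Heisenberg group has Darboux coordinates $\chi=(u,q,-\lambda,\lambda p)$. In these coordinates, scalar multiplication $h_r$ by $r\in\R^\times$ is the linear map $A(r)=\operatorname{diag}(1_{n+1},r1_{n+1})$. The left translations
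\[
(q,u,p)\mapsto(q+a,\;u+b\cdot q+c,\;p+b)
\]
act on $\chi$ by affine maps. We call their linear parts the \emph{shears}.

Let $G\subset\mathrm{Sp}_{n+1}\subset\mathrm{GL}_{2n+2}(\R)$ be a Lie subgroup that contains the shears and is normalized by all $A(r)$. Let $\alpha$ be the degree defined by $A$. An $\alpha$-homogeneous $G$-structure on the symplectization $\widetilde L\subset T^*M$ of a contact manifold can be viewed as a structure on $M$, as follows. Let $\cF(M)$ consist of the pairs $(\epsilon,\psi)$, where $\epsilon\in T^*M$ is non-zero and $\psi:\R^{2n+2}\to T_\epsilon T^*M$ is linear and injective. This is a natural bundle of order two. The group
\[
\widetilde G=\{(r,g)\;:\;r\in\R^\times,\ g\in A(r)^{-1}G\}
\]
acts freely on it by $(\epsilon,\psi)\cdot(r,g)=(r\epsilon,(h_r)_*\circ\psi\circ g)$. By homogeneity, the $G$-structure is a principal $\widetilde G$-subbundle of $\cF(M)$. The coordinate frame of $\chi$ generates such a structure $S_0$ on $K$.

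\begin{corollary}\label{cor:hom}
Let $G$ and $\alpha$ be as above. An $\alpha$-homogeneous $G$-structure on the symplectization of a contact manifold that is formally flat with respect to $S_0$ is homogeneous integrable.
\end{corollary}

\begin{proof}
The structure $S_0$ is left-invariant because $G$ contains the shears. It is a contact model because $\ker\epsilon=\ker\theta$ for all $(\epsilon,\psi)\in S_0$. By Theorem \ref{thm:main}, the given structure is locally equivalent to $S_0$. The cotangent lift of an equivalence commutes with $h_r$. It therefore carries $\chi$ to a homogeneous chart whose coordinate frame lies in the given structure.
\end{proof}

\subsection{Two counterexamples}

We conclude by showing that Theorem \ref{thm:main} does not extend to all nilpotent groups, and that invariance under the Heisenberg group cannot be weakened to transitivity. The idea of building Lewy's equation into a geometric structure is due to Guillemin and Sternberg \cite{GS}.

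On $\C\times\R$, with coordinates $(\zeta,t)$, put
\[
\theta=dt+i(\zeta\,d\bar\zeta-\bar\zeta\,d\zeta),\qquad
\Lambda=\partial_\zeta+i\bar\zeta\,\partial_t,
\]
so that $df=\Lambda f\,d\zeta+\bar\Lambda f\,d\bar\zeta+f_t\,\theta$. By \cite{Lewy}, there is a smooth function $g_0$ such that $\bar\Lambda f=g_0$ has no smooth solution on any non-empty open set.

For a smooth complex function $g(\zeta,t)$, consider on $\R^7=\C\times\R\times\C^2$, with coordinates $(\zeta,t,w,p)$, the rank four distribution
\[
H_g=\ker\theta\cap\ker\eta_g,\qquad\eta_g=dw-p\,d\zeta-g\,d\bar\zeta .
\]
The distribution $H_0$ is spanned by the real and imaginary parts of $\partial_p$ and $\Lambda+p\,\partial_w$. These fields generate a two-step nilpotent Lie algebra of dimension $7$, and $H_0$ is a left-invariant, bracket-generating distribution on the corresponding group.

For $a\in\R$ and $c\in\C$, the restriction of $d(a\theta+\re(c\,\eta_g))$ to $H_g$ is $\re(c\,d\zeta\wedge dp)$ plus a multiple of $d\zeta\wedge d\bar\zeta$. It is non-degenerate exactly when $c\neq0$. Let $M_g$ be the $9$-dimensional manifold of tangent hyperplanes $\ker(a\theta+\re(c\,\eta_g))$ with $c\ne0$. By this non-degeneracy, the tautological hyperplane field on $M_g$ is a contact structure. Let $S^g$ be the pair formed by this contact structure and the plane field tangent to the fibers of $M_g\to\R^7$.

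\begin{theorem}\label{thm:counter}\leavevmode
\begin{enumerate}
\item The distribution $H_{g_0}$ is formally equivalent to $H_0$ at every point, but it is nowhere locally equivalent to $H_0$.
\item The automorphisms of $S^0$ act transitively on the contact manifold $M_0$. The structure $S^{g_0}$ is formally equivalent to $S^0$ at every point, but it is nowhere locally equivalent to $S^0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a complex function $f(\zeta,t)$, the map $\Psi_f:(w,p)\mapsto(w+f,p+\Lambda f)$ satisfies
\[
\Psi_f^*\,\eta_{\bar\Lambda f}=\eta_0+f_t\,\theta .
\]
So it carries $H_0$ to $H_{\bar\Lambda f}$. The equation $\bar\Lambda f=g_0$ can be solved to any finite order at any given point, since the vector field $\bar\Lambda$ does not vanish. This proves the formal equivalence in (1) and in (2).

Suppose that there is a local equivalence from $H_0$ to $H_g$. The multiples of $\theta$ are the only annihilating forms whose differential is degenerate on the distribution, so the equivalence preserves $\ker\theta$. It then preserves the Cauchy characteristics of $\ker\theta$, which are the fibers of the projection to $(\zeta,t)$.

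The submanifold $w=p=0$ is transverse to these fibers, and each of its tangent vectors in $\ker\theta$ lies in $H_0$. By homogeneity, such a submanifold passes through every point. Its image is locally a graph $w=f(\zeta,t)$, $p=f_1(\zeta,t)$, on which $\eta_g$ vanishes along $\ker\theta$. Evaluating on $\bar\Lambda$, we get $\bar\Lambda f=g$. This is impossible for $g=g_0$, and (1) follows.

Automorphisms of $H_0$ lift to automorphisms of $S^0$. They act transitively on $\R^7$. Among those that fix the origin are the maps $(w,p)\mapsto(\mu w,\mu p)$ and the maps $\Psi_f$ with $f=\mu(t+i|\zeta|^2)$, for $\mu\in\C\setminus\{0\}$. They transform $\eta_0$ into $\mu\eta_0$ and $\eta_0+\mu\theta$, respectively, so they generate a group that is transitive on the fiber of $M_0$ over the origin.

Finally, a local equivalence from $S^0$ to $S^{g_0}$ preserves the fibers, and so descends to a local diffeomorphism of $\R^7$. At each point, the differential of the latter sends a non-empty open set of hyperplanes containing $H_0$ to hyperplanes containing $H_{g_0}$. Taking intersections, we see that it sends $H_0$ to $H_{g_0}$. This contradicts (1).
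\end{proof}

\end{document}
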